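\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,enumerate}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\exc}{\operatorname{exc}}
\newcommand{\Lip}{\operatorname{Lip}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remarks}[theorem]{Remarks}
\newtheorem{examples}[theorem]{Examples}
\numberwithin{equation}{section}

\begin{document}
\title{On the Integrability Threshold for Path-by-Path Uniqueness in Dimension One}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine how integrable an autonomous drift must be for a one-dimensional equation with additive Brownian noise to have a unique solution path by path. Uniqueness holds whenever the drift is locally in $L\log^{3/2}L$, hence for drifts in $L^p_{\rm loc}$ with $p>1$. The exponent $3/2$ is optimal: there is a drift lying in $L\log^\gamma L$ for all $\gamma<3/2$ for which the strong solution is unique, while for almost every noise path the solutions are dense among all continuous paths with the same initial value. If uniqueness is required for all initial times and points at once, the threshold in the Lebesgue scale is $p=2$.
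\end{abstract}

\section{Introduction}

Let $W$ be a standard Brownian motion, $T>0$, $x_0\in\R$, and let $b\colon\R\to\R$ be a Borel function. We are concerned with the stochastic differential equation (sde)
\begin{equation}\label{sde}
X_t=x_0+\int_0^t b(X_s)\,ds+W_t\ ,\quad t\in[0,T]\ .
\end{equation}
A \emph{strong solution} is one adapted to the completed filtration of $W$. \emph{Pathwise uniqueness} means that two solutions adapted to a filtration in which $W$ is a Brownian motion are indistinguishable. For these notions, integrability of the drift is enough (Le Gall \cite{LG}):

\begin{theorem}\label{legall}
If $b\in L^1(\R)$, then \eqref{sde} has a pathwise unique strong solution.
\end{theorem}

One may instead freeze a sample path $\omega$ of $W$ and look at the ordinary equation
\begin{equation}\label{ode}
x_t=x_0+\int_0^t b(x_s)\,ds+\omega_t\ ,\quad t\in[0,T]\ .
\end{equation}
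Its solutions are the continuous functions $x$ for which $b(x)$ is integrable in time and the identity holds. \emph{Path-by-path uniqueness} means that \eqref{ode} has at most one solution for almost every $\omega$. This is a stronger property, because the competing solutions may depend on the future of the noise.

Davie \cite{Da} proved path-by-path uniqueness for bounded measurable drifts, and Shaposhnikov \cite{Sh} gave a second proof. Alabert and Le\'on \cite{AL} treated some unbounded drifts in dimension one. Their main theorem asks for continuity, linear growth, monotonicity on each half-line, concavity on the positive one, and some further conditions. Anzeletti, L\^e and Ling \cite{ALL} reached the class of Krylov and R\"ockner \cite{KR}, and Hao and L\^e \cite{HL} its uniformly local version, with multiplicative noise. For equation \eqref{sde}, the last two results require $b\in L^p$ with $p>2$, globally or uniformly locally. To our knowledge they are the best available. Butkovsky, L\^e and Matsuda \cite{BLM} allow smaller $p$, but for fractional noises rougher than Brownian motion.

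Alabert and Le\'on asked whether the two kinds of uniqueness can differ. Shaposhnikov and Wresch \cite{SW}, and Anzeletti \cite{An} in dimension one, showed that they can. Their drifts, built from Bessel bridges, depend on time and are not locally integrable. In the planar examples of Hess-Childs and Rowan \cite{HR}, pathwise uniqueness itself fails. None of this decides whether Theorem \ref{legall} holds path by path.

We show that it does not, and we find where it stops. Write $b\in L\log^\gamma L$ if $\int_\R|b|\log^\gamma(e+|b|)\,dx<\infty$. Theorems \ref{main} and \ref{counter} give:
\begin{quote}
\emph{Path-by-path uniqueness holds for every $b\in L\log^\gamma L$ if and only if $\gamma\ge3/2$.}
\end{quote}
The positive half needs only the local condition. Unlike \cite{Da,ALL,HL}, we work only in dimension one and with autonomous drifts.

The threshold comes from the largest local time that $W$ can have along a curve of bounded variation chosen with knowledge of $W$. Bass and Burdzy \cite{BB1,BB2} showed that the supremum over curves in a H\"older ball of exponent greater than $1/2$ is finite. For bounded variation there is a logarithmic divergence, which can be guessed as follows. Near a curve with local time $D$, the fluctuations of the local time resemble a planar white noise of variance $D$. By analogy with the matching theorem of Leighton and Shor \cite{LS}, optimizing the curve over $n$ dyadic scales should gain $\sqrt D\,n^{3/4}$. The balance $D=\sqrt D\,n^{3/4}$ gives $D=n^{3/2}$. Our upper bound uses Talagrand's approach to that theorem \cite{Ta}. Our lower bound borrows from \cite{AKT,Shor} the idea of choosing the better of two perturbations at each scale, and is turned into solutions by an iteration in the spirit of Nash \cite{Na}.

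Section \ref{sec-main} proves the occupation estimate and the uniqueness theorem. Section \ref{sec-counter} constructs the counterexample. Section \ref{sec-unif} treats uniqueness for all initial conditions outside a single null set, a property also obtained in \cite{ALL} for $p>2$; it holds for $p=2$ and fails for $p<2$. We use the stochastic calculus of \cite{RY} freely.

\section{Main results}\label{sec-main}

If $x$ solves \eqref{ode} with $\omega=W$, then $y=x-W$ is absolutely continuous and
\[
y_t=x_0+\int_0^t b(W_s+y_s)\,ds\ .
\]
Nothing more is known about $y$ in advance. We therefore estimate such integrals simultaneously for all continuous $y$ of bounded variation. The hypotheses on the drift will be:
\begin{enumerate}[H1.]
\item $b\ind_{[-j,j]}\in L\log^{3/2}L$ for every $j$.
\item $b$ is the sum of a function in $L\log^{3/2}L$ and a Borel function of at most linear growth.
\end{enumerate}

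We write $V(y;J)$ for the variation of $y$ on an interval $J$, and $V(y)=V(y;[0,T])$. The increment of a process $S$ over $J$ is $S(J)$, and $\lfloor x\rfloor_r$ is the largest element of $r\Z$ not exceeding $x$. The letters $C,c$ denote positive constants that may change from line to line. We need the following case of Talagrand's ellipsoid theorem.

\begin{lemma}\label{ellipsoid}
Let $\mathcal C\subset\{a\in\ell^2:\sum_j j^2a_j^2\le\beta\}$. There are successively finer partitions $\mathcal A_k$ of $\mathcal C$, with $\mathcal A_0=\{\mathcal C\}$ and $\#\mathcal A_k\le2^{2^k}$, such that
\[
\sum_{k\ge0}4^k\Delta_k(a)^2\le C\beta\ ,\quad a\in\mathcal C\ .
\]
Here $\Delta_k(a)$ is the $\ell^2$-diameter of the element of $\mathcal A_k$ containing $a$, and $C$ is universal.
\end{lemma}
\begin{proof}
This is the bound on the functional $\gamma_{1,2}$ of an ellipsoid in \cite[Chapter 4]{Ta}.
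\end{proof}

\subsection{Local time along curves of bounded variation}

Put $\rho_\lambda(x)=(2\lambda)^{-1}e^{-|x|/\lambda}$. Then
\begin{equation}\label{kernel}
\rho_\lambda(x+z)\le e^{|z|/\lambda}\rho_\lambda(x)\ ,\qquad \lambda\rho_\lambda\le\lambda'\rho_{\lambda'}\quad\text{if }\lambda\le\lambda'\ .
\end{equation}
In this subsection $D$ is a large integer and $K$ is the largest power of $2$ not exceeding $D^{1/100}$. Constants do not depend on $D$.

To a \emph{scale} $R>0$ and a \emph{place} $p\in R\Z$ we associate the \emph{clock}
\[
S^{R,p}_t=\int_0^t\rho_R(W_s+p)\,ds\ .
\]
A \emph{window} is an interval $[\sigma,\sigma']$, where $\sigma$ is a finite stopping time and $\sigma'$ is the time at which this clock has gained a prescribed amount, at most $6DR$. The \emph{enlarged} window lasts until the clock has gained a further $RD^{-2}$.

An \emph{$R$-polygon} is a continuous function on $\R$ whose graph is a broken line with finitely many vertices in $R\Z\times(R/D)\Z$, continued horizontally on both sides. It is a \emph{segment} if it has two vertices.

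By scaling and translation, it suffices to describe a window with $R=1$ and $p=0$. Write $S=S^{1,0}$. Let $\mathcal P$ be the set of $1$-polygons with at most $K^2+1$ vertices, abscissae in $\lfloor S_\sigma\rfloor+[0,9D]$, values in $[-2,2]$ and variation at most $4$. Let $\mathcal Y$ consist of the following processes:
\begin{itemize}
\item $P(S_t)$, with $P\in\mathcal P$;
\item $P(S_t^{1/K,p'})$, where $p'\in K^{-1}\Z\cap[-2,2]$ and $P$ is a $1/K$-segment with values in $[-2,2]$ and abscissae within $D^2$ of $S^{1/K,p'}_\sigma$.
\end{itemize}
This family is known at time $\sigma$, contains the constants in $(KD)^{-1}\Z\cap[-2,2]$, and has at most $e^{K^3}$ elements. For $\lambda\in\{1,\frac1K,\frac1D,\frac1{KD}\}$ set
\[
X_\lambda(Y;J)=\int_J\rho_\lambda(W_t+Y_t)\,dt\ .
\]
For $P\in\mathcal P$, let $\bar P$ be the segment with the same end vertices. Divide the abscissae by $D$ and consider both graphs between these vertices. The \emph{excess} $\exc(P)$ is the difference of their lengths.

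\begin{lemma}\label{local}
For each window there is an $\mathcal F_{\sigma'}$-measurable $\xi\ge1$, with $\E[e^{\xi/2}\mid\mathcal F_\sigma]\le D^C$, such that the following holds for all intervals $J$ in the enlarged window, all $Y,Y'\in\mathcal Y$ and all $P\in\mathcal P$:
\begin{enumerate}[(a)]
\item $|X_\lambda(Y;J)-S(J)|\le C\sqrt{DK^3\xi}$.
\item If $\lambda,\lambda'\le1/D$, then
\[
|X_\lambda(Y;J)-X_{\lambda'}(Y';J)|^2\le CK^3\xi\Big(\int_J|Y-Y'|\,dS+K^3\xi\Big)\ .
\]
\item $|X_{1/D}(P(S);J)-X_{1/D}(\bar P(S);J)|$ is at most
\[
C\sqrt D\,\big(\exc(P)+1/D\big)^{1/4}\big(\log^{3/4}D+\sqrt\xi\big)+CK^4\xi\ .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{kernel}, the enlargement contributes at most $C$ to each $X_\lambda$. So we may take $J\subset[\sigma,\sigma']$. We work conditionally on $\mathcal F_\sigma$.

\textsc{Step 1: a simultaneous martingale bound.} Let $F_\lambda(x)=\int_{-\infty}^x\rho_\lambda$. To a quadruple $(Y,\lambda,Y',\lambda')$ associate
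\[
H=F_\lambda(W+Y)-F_{\lambda'}(W+Y')\ .
\]
Then $H^2\le|H|\le C\rho_1(W)$, so $\int_\sigma^{\sigma'}H^2dt\le CD$. It\^o's formula for the primitive $x^++\lambda^2\rho_\lambda(x)$ of $F_\lambda$ gives
\[
|X_\lambda(Y;J)-X_{\lambda'}(Y';J)|\le2\Big|\int_JH\,dW\Big|+C\ .
\]
Time-change $\int H\,dW$ into a Brownian motion, and take a union bound over the intervals of $[0,CD]$ with integer endpoints. For a suitable $C_1$ and all $u\ge1$,
\[
\Prob\Big(\exists J:\ \Big|\int_JH\,dW\Big|^2>C_1u\Big(1+\int_JH^2dt\Big)\Big)\le CD^2e^{-u}\ .
\]
Give each quadruple the weight $w=3K^3$, except for some that receive smaller weights in Step 3. We will have $\sum e^{-w}\le D^C$. Let $\xi\ge1$ be the least number such that $|\int_JH\,dW|^2\le C_1(\xi+w)(1+\int_JH^2dt)$ for all quadruples and all $J$. Then $\Prob(\xi>u)\le D^Ce^{-u}$, which gives the exponential moment. Moreover
\begin{equation}\label{basic}
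|X_\lambda(Y;J)-X_{\lambda'}(Y';J)|^2\le C(\xi+w)\Big(1+\int_JH^2dt\Big)\ .
\end{equation}

\textsc{Step 2: variance and area.} Taking $(Y',\lambda')=(0,1)$ gives
\[
|X_\lambda(Y;J)-S(J)|^2\le CK^3\xi\,(1+S(J))\ .
\]
This proves (a). With $\eps=1/D$ it also gives
\begin{equation}\label{star}
X_\eps(Y;J)\le C(S(J)+K^3\xi)\ ,
\end{equation}
for $Y\in\mathcal Y$ and, by \eqref{kernel}, for every constant $Y=z\in[-2,2]$.

If $\lambda,\lambda'\le\eps$, then $|F_\lambda-F_\eps|\le\eps\rho_\eps$, and likewise for $\lambda'$. Hence
\[
\int_J|H|\,dt\le\eps X_\eps(Y;J)+\eps X_\eps(Y';J)+\int_{-2}^2X_\eps(z;J_z)\,dz\ ,
\]
where $J_z$ is the set of times in $J$ at which $z$ lies between $Y$ and $Y'$. It is a union of $n(z)$ intervals, and $\int_{-2}^2n(z)\,dz\le4+V(Y;J)+V(Y';J)\le12$. Applying \eqref{star} on each interval,
\begin{equation}\label{area}
\int_JH^2dt\le C\Big(\int_J|Y-Y'|\,dS+K^3\xi\Big)\ .
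\end{equation}
This proves (b).

\textsc{Step 3: chaining.} Fix two end vertices and a number $\beta=2^j/D\le30$, $j\ge0$. There are at most $D^C$ choices. Let $\mathcal C$ be the set of $P\in\mathcal P$ with these end vertices and $\exc(P)\le\beta$.

Let $\gamma_P\colon[0,1]\to\R^2$ traverse the rescaled graph of $P$ at constant speed, which is at most $13$. The integral $\int_0^1|\dot\gamma_P-\dot\gamma_{\bar P}|^2$ is the difference of the squared lengths, so it is at most $C\beta$. Thus Lemma \ref{ellipsoid} applies to the sine coefficients of $\gamma_P-\gamma_{\bar P}$. The linear homotopy from $\gamma_P$ to $\gamma_{P'}$ covers the region between the two graphs, and its Jacobian is at most $13|\gamma_P-\gamma_{P'}|$. Therefore
\[
\int_J|P(S)-P'(S)|\,dS\le\int_\R|P-P'|\le CD\|\gamma_P-\gamma_{P'}\|_{L^2}\ .
\]

Choose a representative in each element of each $\mathcal A_k$. Let $\pi_kP$ be the one for the element containing $P$, with $\pi_0P=\bar P$. Let $k_*$ be the least integer with $2^{k_*}\ge K^3$. For $k<k_*$ there are at most $2^{2^{k+1}}$ pairs $(\pi_kP,\pi_{k+1}P)$. Give them, with $\lambda=\lambda'=1/D$, the weight $2^{k+2}$; a quadruple with several weights keeps the smallest. Then $\sum e^{-w}\le D^C$, as announced.

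Apply \eqref{basic} and \eqref{area} along the chain $\pi_0P,\dots,\pi_{k_*}P,P$. The quantity in (c) is at most
\[
C\sum_{k\le k_*}\sqrt{(\xi+2^k)(D\Delta_k+K^3\xi)}
\le C\sqrt D\sum_{k\le k_*}\big(\sqrt{2^k\Delta_k}+\sqrt{\xi\Delta_k}\big)+CK^4\xi\ .
\]
By H\"older's inequality, $\sum_{k\le k_*}\sqrt{2^k\Delta_k}\le C(k_*+1)^{3/4}\beta^{1/4}$. Also $\sum_k\sqrt{\Delta_k}\le C\beta^{1/4}$. Since $k_*\le C\log D$, the least admissible $\beta$ gives (c).
\end{proof}

Now fix an integer $m$ and put $R_i=K^{-i}$ for $0\le i\le m$. For a continuous $y$ of bounded variation on $[0,T]$, define
\[
\nu_i(J)=V(y;J)+\frac1D\int_J\rho_{R_i}(W+y)\,dt\ ,\qquad M=1+|y_0|+\max_{i\le m}\nu_i([0,T])\ .
\]
Cut $[0,T]$ into as few intervals as possible with $\nu_0\le R_0$. These are the \emph{cells} of level $0$. Cut each cell of level $i$ into as few \emph{children} as possible with $\nu_{i+1}\le R_{i+1}$. Since $\nu_{i+1}\le K\nu_i$, a cell has at most $K^2$ children. By induction, there are at most $2M/R_i$ cells of level $i$.

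For a cell $I=[s,t]$ of scale $R=R_i$, let $p_I$ be a point of $R\Z$ nearest to $y_s$, and put $S^I=S^{R,p_I}$. On $I$ we have $|y-p_I|\le3R/2$, so
\begin{equation}\label{clocks}
\frac15S^I(I)\le\int_I\rho_R(W+y)\,dt\le5S^I(I)\ ,\qquad S^I(I)\le5DR\ .
\end{equation}

\begin{lemma}\label{chain}
Outside an event of probability at most $2(m+1)D^{-10}$, the following holds for all $y$ and all $i\le m$. Each cell $I$ of level $i$ lies in an enlarged window of scale $R_i$ and place $p_I$, and the variables $\xi_I$ of these windows satisfy
\[
R_i\sum_I\xi_I\le CM\log D\ .
\]
\end{lemma}
\begin{proof}
Let $R=R_i$. A \emph{code} of length $N$ consists of places $p_1,\dots,p_N$, with $|p_1|\le NR$ and $|p_{k+1}-p_k|\le2R$, and of amounts $a_k\in RD^{-2}\Z\cap[0,6DR]$. It determines consecutive windows $[\sigma_{k-1},\sigma_k]$, starting from $\sigma_0=0$, during which $S^{R,p_k}$ gains $a_k$. There are at most $D^{4N}$ codes, and each satisfies $\E\exp(\frac12\sum_k\xi_k)\le D^{CN}$. Hence, outside an event of probability $\sum_{N\ge1}D^{-10N}$, every code satisfies $\sum_k\xi_k\le CN\log D$.

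Given $y$, let $[t_{k-1},t_k]$ be its cells and $p_k$ their places. Choose successively the largest $a_k\in RD^{-2}\Z$ for which $\sigma_k\le t_k$. The $k$-th clock gains less than $RD^{-2}$ on $[\sigma_k,t_k]$, so the $k$-th enlarged window contains the $k$-th cell. By \eqref{kernel} and \eqref{clocks}, $a_k\le e^2RD^{-2}+5DR\le6DR$. Appending windows of length zero, we obtain a code of length $\lceil2M/R\rceil$.
\end{proof}

We next straighten $y$ on each cell. For $I=[s,t]$ of scale $R$, let $P_I$ be the $R$-segment from $(\lfloor S^I_s\rfloor_R,\lfloor y_s\rfloor_{R/D})$ to $(\lfloor S^I_t\rfloor_R+R,\lfloor y_t\rfloor_{R/D})$. Put
\[
Y^I=P_I(S^I)\ ,\quad G(I)=\int_I\rho_{R/D}(W+Y^I)\,dt\ ,\quad v(I)=\big(G(I)/D,\ y_t-y_s\big)\in\R^2\ .
\]
For cells of level less than $m$, with sums running over the children $J$ of $I$, put
\[
\Gamma(I)=\Big|G(I)-\sum_JG(J)\Big|\ ,\qquad\beta(I)=\sum_J|v(J)|-\Big|\sum_Jv(J)\Big|\ .
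\]

\begin{lemma}\label{step}
In the situation of Lemma \ref{chain}, $|G(I)-S^I(I)|\le CRK^2\sqrt D\,\xi_I$, and
\[
\Gamma(I)\le C\sqrt D\,R^{3/4}\beta(I)^{1/4}\big(\log^{3/4}D+\sqrt{\xi_I}\big)+CRK^6D^{1/4}\xi_I\ .
\]
\end{lemma}
\begin{proof}
Normalize so that $R=1$ and $p_I=0$. The processes $Y^I$, $Y^J$ and the constants $p_J$ belong to $\mathcal Y$. Let $\eta=C\sqrt{DK^3\xi}$. By Lemma \ref{local}(a), the quantities
\[
|G(I)-S(I)|\ ,\qquad|G(J)-S(J)|\ ,\qquad|S^J(J')-S(J')|\quad(J'\subset J)
\]
are all at most $\eta$. This gives the first assertion, and also $\Gamma(I)\le2\eta_1$ with $\eta_1=K^2(\eta+1)$. If $\eta_1>D$, then $\eta_1\le\eta_1^2/D\le CK^7\xi\le CD^{1/4}\xi$ and we are done. Assume $\eta_1\le D$.

Write the children as $J_j=[t_{j-1},t_j]$. Let $P$ have vertices $(u_j,\lfloor y_{t_j}\rfloor_{1/D})$, where
\[
u_0=\lfloor S_{t_0}\rfloor\ ,\qquad u_j=u_{j-1}+\lfloor G(J_j)\rfloor+1\ .
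\]
Then $|u_j-S_{t_j}|\le2\eta_1$, so $P\in\mathcal P$. Each rescaled edge of $P$ is within $C/D$ of $v(J_j)$, so $\exc(P)\le\beta(I)+CK^2/D$.

At a time $t\in J_j$, let $\theta\in[0,1]$ be the fraction of the segment $P_{J_j}$ that the clock $S^{J_j}$ has traversed. Put $\phi=u_{j-1}+\theta(u_j-u_{j-1})$. Then $|Y^{J_j}_t-P(\phi)|\le2/D$, and the bounds above give $|\phi-S_t|\le C\eta_1$. Consequently
\[
|Y^{J_j}_t-P(S_t)|\le2/D+V\big(P;[S_t-C\eta_1,S_t+C\eta_1]\big)\ .
\]
Integrating, $\int_{J_j}|Y^{J_j}-P(S)|\,dS\le C\eta_1$. In the same way, $\int_I|Y^I-\bar P(S)|\,dS\le C\eta_1$.

By Lemma \ref{local}(b), we may thus replace $\sum_JG(J)$ by $X_{1/D}(P(S);I)$, and $G(I)$ by $X_{1/D}(\bar P(S);I)$. The total error is at most
\[
CK^2\sqrt{K^3\xi(\eta_1+K^3\xi)}\le CK^6D^{1/4}\xi\ .
\]
Lemma \ref{local}(c) finishes the proof.
\end{proof}

\begin{proposition}\label{loctime}
There are deterministic powers of two $r_n\le2^{-n}$ such that, almost surely, for all large $n$ and all continuous $y$ of bounded variation,
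\[
\int_0^T\rho_{r_n}(W_t+y_t)\,dt\le Cn^{3/2}\big(1+|y_0|+V(y)\big)\ .
\]
\end{proposition}
\begin{proof}
Take $D=\lceil An^{3/2}\rceil$, with a constant $A$ to be chosen. Let $m$ be the least integer with $K^{-m}\le2^{-n}$, and put $r_n=K^{-m}$. Then $m\log D\le Cn$ for large $n$. By the Borel--Cantelli lemma, the conclusion of Lemma \ref{chain} holds for all large $n$. The terms $o(\cdot)$ below refer to $n\to\infty$ and are uniform in $y$.

Let $\Gamma$ and $B$ be the sums of $\Gamma(I)$ and $\beta(I)$ over all cells of levels less than $m$. Over these cells, $\sum R\log D$ and $\sum R\xi_I$ are both at most $CnM$. Lemma \ref{step} and H\"older's inequality give
\begin{equation}\label{gain}
\frac\Gamma D\le\frac{C}{\sqrt D}B^{1/4}(nM)^{3/4}+\frac{CK^6n}{D^{3/4}}M\le\frac C{\sqrt A}B^{1/4}M^{3/4}+o(1)M\ .
\end{equation}

Let $\Lambda_i=\int_0^T\rho_{R_i}(W+y)\,dt$, so that $\Lambda_i\le DM$. Let $G_i$ be the sum of $G(I)$ over level $i$. By \eqref{clocks} and the first part of Lemma \ref{step},
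\[
G_i\le5\Lambda_i+o(D)M\ ,\qquad\Lambda_i\le5G_i+o(D)M\ .
\]
Moreover $\beta(I)\le\sum_J|v(J)|-|v(I)|+\Gamma(I)/D$. This telescopes over the levels:
\[
B\le V(y)+G_m/D+\Gamma/D\le7M+\Gamma/D\ .
\]
Insert this in \eqref{gain} and fix $A$ large. We obtain $\Gamma\le DM/20$ for large $n$.

Finally $G_i\le G_0+\Gamma$ and $\Lambda_0\le T$, so $\Lambda_i\le DM/2$ for every $i$. By the definition of $M$, this implies $M\le2(1+|y_0|+V(y))$. The bound $\Lambda_m\le DM/2$ is then the assertion.
\end{proof}

\subsection{Occupation times and uniqueness}

Let $\psi(v)=v\log^{3/2}(e+1/v)$, with $\psi(0)=0$. This function is increasing.

\begin{theorem}\label{occupation}
There is an almost surely finite random variable $C_W$ such that, for all continuous $y$ of bounded variation and all Borel sets $A$,
\[
\int_0^T\ind_A(W_t+y_t)\,dt\le C_W\big(1+V(y)\big)\,\psi(|A|)\ .
\]
\end{theorem}
\begin{proof}
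Translating $A$, we may assume $y_0=0$. Let $\mu$ be the occupation measure of $W+y$. For $r=2^{-j}$, cut $[0,T]$ into $\lceil r^{-6/5}\rceil$ intervals $I$ of equal length $\tau$, and freeze $y$ on each of them. Since $\|\rho_r(\cdot+h)-\rho_r\|_1\le|h|/r$,
\[
\|\mu*\rho_r-\mu*\rho_{2r}\|_1\le\frac{2\tau}rV(y)+\sum_I\|L_I*(\rho_r-\rho_{2r})\|_1\ ,
\]
where $L_I$ is the occupation density of $W$ during $I$. The last sum does not involve $y$. Tanaka's formula and scaling give the standard bound $\E\|L_I(\cdot+h)-L_I\|_1\le C\tau^{3/4}|h|^{1/2}$. So that sum has expectation at most $Cr^{1/5}$, and it is almost surely at most $C_Wr^{1/6}$ for all $j$. Summing over dyadic scales, $\mu$ has a density and
\[
\|\mu-\mu*\rho_r\|_1\le C_Wr^{1/6}(1+V(y))\ .
\]

The measure $\mu$ is carried by $\{|z|\le\|W\|_\infty+V(y)\}$. For such $z$, apply Proposition \ref{loctime} to the path $y-z$. For all $n\ge n_0(W)$ we obtain
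\[
\mu(A)\le C_W(1+V(y))\big(n^{3/2}|A|+2^{-n/6}\big)\ .
\]
Take $n=\max\{n_0,\lceil6\log_2(1/|A|)\rceil\}$.
\end{proof}

We can now prove the uniqueness theorem. Comparing the extremal solutions after showing that they are adapted is the method of \cite{AL}; see also \cite{BB0}.

\begin{theorem}\label{main}
Let $b$ satisfy H1, and fix $x_0\in\R$. For almost every Brownian path, and for every $t\le T$, equation \eqref{ode} has at most one solution on $[0,t]$. The solution exists up to a possible explosion time and is a strong solution of \eqref{sde}. Under H2 there is no explosion.
\end{theorem}
\begin{proof}
For a Borel function $f$ put $N(f)=\int_0^\infty\psi(|\{|f|>u\}|)\,du$. Theorem \ref{occupation} gives
\[
\int_0^T|f(W+y)|\,dt\le C_W(1+V(y))N(f)\ .
\]
We have $\psi(v)\le Cv\log^{3/2}(e+u)+\psi((e+u)^{-2})$ for all $u,v\ge0$. So $N(f)<\infty$ when $f\in L\log^{3/2}L$, and then $N(f\ind_{\{|f|>k\}})\to0$ by dominated convergence.

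Suppose first that $b$ has compact support. By Lusin's theorem, $b\ind_{\{|b|\le k\}}$ agrees with a continuous function $b_k$, with $|b_k|\le k$, outside a set of arbitrarily small measure. Hence we can choose the $b_k$ so that, for some $\eps_k\to0$ and all $y$,
\begin{equation}\label{approx}
\int_0^T|b-b_k|(W+y)\,dt\le C_W\eps_k(1+V(y))\ .
\end{equation}

\textsc{Step 1: compactness.} Fix a path with $C_W<\infty$, and a $k$ such that $C_W\eps_j\le1/4$ for all $j\ge k$. Let $x=W+y$ solve the equation on a subinterval of $[0,T]$, with drift $b$ or with drift $b_j$, $j\ge k$. Extend $y$ by constants. Then \eqref{approx} gives $V(y)\le kT+\frac12(1+V(y))$, that is, $V(y)\le2kT+1$.

On the set of paths satisfying this bound, the map $y\mapsto\int_0^\cdot b(W+y)\,ds$ is the uniform limit of the corresponding maps for $b_j$. It is therefore continuous for uniform convergence, and its range is equicontinuous. Peano's theorem for $b_j$ and the Arzel\`a--Ascoli theorem now show that solutions exist up to time $T$ from every initial time and point. They also show that the set of solutions of \eqref{ode} is compact.

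\textsc{Step 2: extremal solutions.} Two absolutely continuous functions have the same derivative almost everywhere on the set where they agree. So the maximum and the minimum of two solutions are solutions. By compactness there are a largest solution $\overline X$ and a smallest one $\underline X$.

Every solution on $[0,t]$ extends to $[0,T]$. Thus $\overline X_t>a$ if and only if some solution on $[0,t]$ ends above $a$. This event is the projection of a Borel subset of $C([0,t])^2$, so it belongs to the completion of $\sigma(W_s,s\le t)$. Hence $\overline X$ is adapted, and so is $\underline X$.

\textsc{Step 3: they coincide.} Let $\Phi(x)=\int_0^x\exp(-2\int_0^zb)\,dz$. It is strictly increasing, $\Phi'$ is bounded, and $\frac12\Phi''+b\Phi'=0$ almost everywhere. By the It\^o--Tanaka and occupation formulas, $\Phi(\overline X)$ and $\Phi(\underline X)$ are martingales. They are ordered and start at the same point, so they are equal.

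For general $b$, apply this to every $b\ind_{[-j,j]}$. A solution on $[0,t]$ is bounded, so it solves the truncated equations for large $j$; this gives uniqueness. The solutions of the truncated equations are consistent up to their exit times, and they define a strong solution up to explosion. Under H2, truncating the $L\log^{3/2}L$ part at a large level gives
\[
V(y;[0,t])\le C_W'+\tfrac12V(y;[0,t])+C\int_0^t|W_s+y_s|\,ds\ ,
\]
with $C_W'$ finite. Gronwall's lemma excludes explosion.
\end{proof}

\begin{examples}
Hypothesis H1 holds if $b\in L^p_{\rm loc}$ for some $p>1$. This includes the drifts of \cite{AL}, and $|x|^{-\alpha}$ for all $\alpha<1$. It also holds for $|x|^{-1}\log^{-\beta}(e+1/|x|)$ with $\beta>5/2$, which lies in no $L^p_{\rm loc}$ with $p>1$. The value given to $b$ at the singularity does not matter: by Theorem \ref{occupation}, outside one null set of Brownian paths, changing any drift on a Lebesgue null set leaves its solutions unchanged.
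\end{examples}

\section{The case of an integrable drift}\label{sec-counter}

We now show that the exponent $3/2$ cannot be lowered. The first step is to make a very narrow peak of the drift, of small mass $1/D$, push an anticipating path as hard as a peak whose mass does not depend on $D$.

\subsection{A single peak}

Fix a smooth even probability density $\varphi$ supported in $[-1,1]$, and put $\varphi_\lambda=\lambda^{-1}\varphi(\cdot/\lambda)$. Let $L^z_t$ be the occupation density of $W$. Tanaka's formula and monotone convergence show that, for any stopping time $\tau$ and any $z,z'$,
\begin{equation}\label{wald}
\E L^z_\tau\le\E L^{z'}_\tau+2|z-z'|\ .
\end{equation}
We allow auxiliary coin tosses, independent of $W$ and known at time $0$. In this section $D$ is a large integer and $K=2D^3$.

A \emph{strategy} is a measurable rule that produces, from $W$ and the coins, two objects:
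\begin{itemize}
\item a finite stopping time $\tau$ with $W_\tau=1$;
\item an absolutely continuous non-decreasing path $a$ on $[0,\tau]$, going from $0$ to $1$.
\end{itemize}
The path $a$ need not be adapted. The \emph{cost} and the \emph{error} of the strategy are
\[
\ell=L^1_\tau\ ,\qquad\mathcal E_\lambda=\int_0^\tau\big|\dot a_t-D^{-1}\varphi_\lambda(W_t-a_t)\big|\,dt\ .
\]
The strategy has \emph{type} $(\delta,\lambda,p,\zeta)$ if $\E\ell=\delta$, $\E\ell^2\le4\delta^2$, and $\mathcal E_\lambda\le p+Z$ for some $Z\ge0$ with $\E Z\le\zeta$.

Fix a small $\kappa>0$. For $\delta>0$ write
\[
\alpha=\delta^{1/3-\kappa}\ ,\qquad h=\delta^{2/3-\kappa}\ ,\qquad\delta_\pm=\delta+\alpha\pm h\ .
\]

\begin{lemma}\label{race}
There is $\delta_*$, depending only on $\kappa$, with the following properties.
\begin{enumerate}[(a)]
\item If $\delta\ge\delta_*/2$ and $\lambda\le1$, there is a strategy of type $(\delta,\lambda,|1-\delta/D|+C/D,\lambda)$.
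\item If $\delta_*\le\delta\le D$ and there are strategies of types $(\delta_\pm,K\lambda,p_\pm,\zeta)$, then there is one of type $(\delta,\lambda,\frac12(p_++p_-),2\zeta)$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) For $\delta'\ge1$, solve $\dot a=\varphi_\lambda(W-a)/\delta'$, $a_0=0$, until the time $\sigma$ at which $a=1$. Let $F''=2\varphi_\lambda$, with $F(x)=|x|$ for $|x|\ge\lambda$. Compare It\^o's formula for $F(W-a)$ with Tanaka's formula for $|W-1|$. For $t\le\sigma$ this gives
\[
L^1_t=\delta'a_t+N_t+O(1)\ ,
\]
where $N$ is a martingale whose integrand is bounded and vanishes unless $W\in[-1,2]$. Hence $\E L^1_\sigma\le\delta'+C$, and in particular $\sigma<\infty$. By \eqref{wald}, $\E\langle N\rangle_\sigma\le C\delta'$. Therefore $|\E L^1_\sigma-\delta'|\le C_0$ for a constant $C_0$, and $\|L^1_\sigma-\delta'\|_2\le C\sqrt{\delta'}$.

The error up to $\sigma$ equals $|1-\delta'/D|$. Keep $a=1$ from $\sigma$ until $W$ next hits $1$. This adds nothing to the cost. Since $|W_\sigma-1|\le\lambda$, it adds an error of mean at most $2\lambda/D\le\lambda$. Finally, choose between $\delta'=\delta\pm C_0$ with a coin biased so that the mean cost is $\delta$.

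(b) Consider two strategies driven by the same $W$. Strategy $A$ runs in succession $K/2$ copies of the $\delta_+$ strategy and then $K/2$ copies of the $\delta_-$ strategy. Each copy is scaled by $1/K$ in space and $1/K^2$ in time, and uses fresh coins. Strategy $B$ does the same in the opposite order. Each has error at most $\frac12(p_++p_-)$ plus a variable of mean at most $\zeta$.

The \emph{race} stops as soon as one of $A$, $B$ finishes, and returns the path of the winner. Its error is at most $\frac12(p_++p_-)$ plus a variable of mean at most $2\zeta$. We must estimate its cost.

Let $\tau^A_k$ be the time at which $A$ completes its $k$-th copy, so that $W_{\tau^A_k}=k/K$. The costs $c^A_k=L^{k/K}_{\tau^A_k}-L^{k/K}_{\tau^A_{k-1}}$ are independent, with means $\delta_\pm/K$. The sum of their variances is at most $16\delta^2/K\le1$. For $z\in[0,1]$ and $k=\lfloor Kz\rfloor$, put $\ell^A(z)=L^z_{\tau^A_k}$. Applying Tanaka's formula successively on the intervals $(j/K,(j+1)/K]$,
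\begin{equation}\label{rayknight}
\ell^A(z)=\sum_{j\le k}c^A_j+2\int_0^\infty H^A_t\ind_{\{W_t\le z\}}\,dW_t\ ,
\end{equation}
where
\[
H^A_t=\sum_{j=0}^{K-1}\ind\big\{t\le\tau^A_j,\ j/K<W_t\le(j+1)/K\big\}\ .
\]
By the occupation formula, $\int_0^\infty(H^A_t)^2dt=\int_0^1\ell^A(z)\,dz$. This has finite mean by \eqref{wald}, and so mean at most $2\delta$ by \eqref{rayknight}. Thus the cost $\ell^A(1)$ has mean $\delta+\alpha$ and second moment at most $4\delta^2$, if $\delta_*$ is large. The same holds for $B$.

Let $G=\ell^A-\ell^B$ and $\mathcal M=\int(H^A-H^B)\,dW$. The occupation formula gives
\[
U:=\langle\mathcal M\rangle_\infty=\int_0^1|G(z)|\,dz\ .
\]
By \eqref{rayknight},
\[
\E G(z)=\frac{2h}K\min(k,K-k)\ ,\qquad\|G(z)-\E G(z)\|_2\le2+2\sqrt{\E U}\ .
\]
Since $\int_0^1\E G(z)\,dz=h/2$, we get $\E|U-h/2|\le2+2\sqrt{\E U}$. It follows that $\E|U-h/2|\le C\sqrt h$, and so $\Prob(U\ge h/4)\ge1/2$ for large $\delta_*$.

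By time change, $\Prob(\sup|\mathcal M|\ge c\sqrt h)\ge1/4$. Doob's inequality then gives $\E|\mathcal M_\infty|\ge c\sqrt h$. By \eqref{rayknight} again, $\E|G(1)|\ge2\E|\mathcal M_\infty|-2\ge c\sqrt h$. The mean cost of the race is therefore
\[
\E\min\{\ell^A(1),\ell^B(1)\}=\delta+\alpha-\tfrac12\E|G(1)|\le\delta\ ,
\]
because $\alpha=o(\sqrt h)$. Choose between the race and $A$ with a coin biased so that the mean cost is exactly $\delta$. The cost never exceeds $\ell^A(1)$, so the second moment bound holds too.
\end{proof}

\begin{proposition}\label{peak}
For each $\eps>0$ there is $\delta_0$ such that, for all large $D$, there are $\lambda\le1$ with $\log(1/\lambda)\le D^{2/3+3\kappa}$ and a strategy with $\E\ell=\delta_0$ and $\E\mathcal E_\lambda\le\eps$.
\end{proposition}
\begin{proof}
Let $n=\lceil D^{2/3+2\kappa}\rceil$ and $\lambda=(4K)^{-n}$. Consider the Markov chain $(\delta_j)$ that starts at $\delta_0>\delta_*$ and moves from $\delta$ to $\delta_+$ or $\delta_-$ with equal probabilities. Let $\nu$ be the minimum of $n$ and its exit time from $[\delta_*,D)$.

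On the finite tree of its trajectories, use Lemma \ref{race}(a) at the leaves and Lemma \ref{race}(b) at the other nodes, with width $K^j\lambda$ at depth $j$. Since $K^j\lambda\le4^{-n}$, we obtain at the root a strategy with mean cost $\delta_0$ and
\[
\E\mathcal E_\lambda\le\E|1-\delta_\nu/D|+C/D+2^{-n}\ .
\]
Here $|1-\delta_\nu/D|\le1$ always, and $|1-\delta_\nu/D|\le2D^{-1/3}$ if $\delta_\nu\ge D$.

Because $h^2\le\alpha\delta$, we have $\delta_+\delta_-\ge\delta(\delta+\alpha)$. This has two consequences. First, $1/\delta_j$ is a supermartingale up to time $\nu$, so $\Prob(\delta_\nu<\delta_*)\le\delta_*/\delta_0$. Second, before $\nu$ the mean increment of $\log\delta_j$ is at least $\frac14D^{-2/3-\kappa}$. Hence $\E\nu\le4D^{2/3+\kappa}\log(2D)$, and $\Prob(\nu=n)\to0$ as $D\to\infty$. Take $\delta_0$ large, and then $D$ large.
\end{proof}

\subsection{A drift with a dense set of solutions}

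Let $\|\cdot\|_\gamma$ be the Luxemburg norm of $L\log^\gamma L$, which increases with $\gamma\ge0$. Let $\mathcal Q$ be the set of polynomials with rational coefficients that vanish at $0$. For the norm $V$, it is dense in the space of absolutely continuous paths starting at $0$.

\begin{lemma}\label{comb}
Let $0\le\gamma<3/2$ and $\eps>0$, and let finitely many pairs $(q,f)\in\mathcal Q^2$ be given. There is $g\in C_c^\infty(\R)$ with $\|g\|_\gamma<\eps$ and the following property. With probability greater than $1-\eps$, for each pair there is an absolutely continuous $u$ with $u_0=0$ and
\[
\|u-f\|_\infty<\eps\ ,\quad V(u)<V(f)+\eps\ ,\quad\int_0^T|\dot u-g(W+q+u)|\,dt<\eps\ .
\]
\end{lemma}
\begin{proof}
The existence of $u$ is an open condition on the path $W+q$. By the Cameron--Martin theorem, it suffices to take $q=0$ and to make the probability of failure arbitrarily small for each $f$.

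Choose $\kappa$ with $\gamma(2/3+3\kappa)<1$. Choose $A$ so that the event $\Omega_A$ on which $\|W\|_\infty+\|f\|_\infty\le A$ for every $f$ has probability close to $1$. Apply Proposition \ref{peak} with a small $\eps'$ in place of $\eps$. For a small $r>0$, put $d=r^{2/3}$ and
\[
g(x)=\frac1D\sum_{|jd|\le A}(-1)^j\varphi_{r\lambda}(x-jd)\ .
\]
For fixed $r$ and $A$, we have $\|g\|_1=O(1/D)$ and $\log(e+\|g\|_\infty)=O(D^{2/3+3\kappa})$. Hence $\|g\|_\gamma\to0$ as $D\to\infty$.

Fix $f$. Let $t_0=0$, and let $t_i$ be the first time after $t_{i-1}$ at which $|f-f_{t_{i-1}}|=r$. There are at most $V(f)/r$ blocks $[t_{i-1},t_i]$ in $[0,T]$, each of length at least $r/\|\dot f\|_\infty$. On each block, $u$ will move monotonically from $f_{t_{i-1}}$ to $f_{t_i}$. After the last block it will stay constant. Thus $\|u-f\|_\infty\le2r$ and $V(u)\le V(f)$.

Suppose that $u$ must decrease on the block. Keep it constant until the first time $\theta\ge t_{i-1}$ at which $W+f_{t_{i-1}}$ hits an odd multiple of $d$. Run the strategy for the Brownian motion $\widetilde W_t=(W_{\theta+r^2t}-W_\theta)/r$, and set
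\[
u_{\theta+r^2t}=f_{t_{i-1}}-ra_t\ ,\quad t\le\tau\ .
\]
Afterwards keep $u$ constant. If $u$ must increase, use the even multiples of $d$, the motion $-\widetilde W$, and $+ra_t$.

Call the block \emph{good} if $\theta+r^2\tau\le t_i$ and $r\sup_{t\le\tau}|\widetilde W_t|\le d/2$. On a bad block, discard the above and let $u$ be affine. We have $\E(\theta-t_{i-1})\le r^{4/3}$. Since $\E L^1_\tau=\delta_0$, the variables $\tau$ and $\sup_{t\le\tau}|\widetilde W_t|$ are tight uniformly in $D$. So we can fix $r$, independently of $D$, such that each block is bad with probability at most $\eps'$.

On $\Omega_A$, during the run in a good block, $W+u$ meets only one peak of $g$. The contribution of the run to $\int|\dot u-g(W+u)|\,dt$ is then exactly $r\mathcal E_\lambda$. At all other times $u$ agrees with one of three deterministic paths $v$: the two step functions and the affine interpolation defined by the values $f_{t_i}$. For each of them, $\E\int_0^T|g(W+v)|\,dt\le\sqrt T\|g\|_1$. Therefore
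\[
\E\Big[\ind_{\Omega_A}\int_0^T|\dot u-g(W+u)|\,dt\Big]\le2\eps'V(f)+3\sqrt T\|g\|_1\ .
\]
Take $D$ large and use Markov's inequality.
\end{proof}

\begin{theorem}\label{counter}
Fix $x_0$ and $T$. There is a Borel function $b$, belonging to $L\log^\gamma L$ for every $\gamma<3/2$, with the following property. For almost every Brownian path, the solutions of \eqref{ode} are dense in $\{x\in C([0,T]):x(0)=x_0\}$.
\end{theorem}
\begin{proof}
We may take $x_0=0$. For a continuous drift $b$, put
\[
\mathcal D_b(y)=\int_0^T|\dot y-b(W+y)|\,dt\ .
\]
Fix $\gamma_n\uparrow3/2$. We construct functions $g_n\in C_c^\infty$, with $g_0=0$ and partial sums $b_n=g_0+\dots+g_n$, and finite sets $\mathcal Q_n\uparrow\mathcal Q$. Once $b_n$ is known, choose $\eps_n\le\eps_{n-1}/2$ with
\begin{equation}\label{lip}
\eps_n(1+\Lip b_n+\Lip g_n)\le2^{-n}\ .
\end{equation}
We claim that $g_{n+1}$ and $\mathcal Q_{n+1}$ can be chosen with $\|g_{n+1}\|_{\gamma_n}\le2^{-n}$ and so that, with probability at least $1-2^{-n}$, each $y\in\mathcal Q_n$ has a \emph{successor} $y'\in\mathcal Q_{n+1}$ satisfying
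\begin{equation}\label{succ}
\begin{gathered}
\|y'-y\|_\infty<\eps_n\ ,\qquad\mathcal D_{b_{n+1}}(y')<\eps_n\ ,\\
\int_0^T|g_{n+1}(W+y')|\,dt<\mathcal D_{b_n}(y)+\eps_n\ .
\end{gathered}
\end{equation}

To see this, let $\eps$ be small and put $Z^y=\int_0^\cdot b_n(W+y)\,ds$. There is a finite subset of $\mathcal Q$ such that, with probability greater than $1-\eps$, for each $y\in\mathcal Q_n$ it contains a $q$ with $V(Z^y-q)<\eps$. Apply Lemma \ref{comb} to all the pairs $(q,y-q)$ that can arise. Let $g_{n+1}=g$ and $y'=q+u$. Then $\|y'-y\|_\infty<\eps$, and
\begin{gather*}
\mathcal D_{b_{n+1}}(y')<(2+T\Lip b_n)\,\eps\ ,\\
\int_0^T|g(W+y')|\,dt<V(y-q)+2\eps<\mathcal D_{b_n}(y)+3\eps\ .
\end{gather*}
So \eqref{succ} holds if $\eps$ is small. The inequalities are strict, so $y'$ can be taken in $\mathcal Q$. With an arbitrarily small loss of probability, it can be taken in a finite deterministic set $\mathcal Q_{n+1}$. We enlarge this set to contain $\mathcal Q_n$ and the first $n$ elements of $\mathcal Q$. This proves the claim.

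Define $b=\sum_ng_n$ where the series converges absolutely, and $b=0$ elsewhere. Then $b\in L\log^\gamma L$ for all $\gamma<3/2$.

Almost surely, successors exist at all sufficiently late stages. Given $y\in\mathcal Q$ and a large $N$, start from $y^N=y$ and take successors $y^{N+1},y^{N+2},\dots$ They converge uniformly to a path $y^\infty$, with $\|y^\infty-y^n\|_\infty\le2\eps_n$. By \eqref{lip} and \eqref{succ}, for $n\ge N+2$,
\[
\int_0^T|g_n(W+y^\infty)|\,dt\le\eps_{n-2}+\eps_{n-1}+2T2^{-n}\ .
\]
This is summable. Hence $b(W+y^\infty)$ is integrable, and it is the limit of $b_n(W+y^\infty)$ in $L^1([0,T])$. Moreover, for $n>N$,
\[
\sup_t\Big|y^n_t-\int_0^tb_n(W+y^\infty)\,ds\Big|\le\eps_{n-1}+2T2^{-n}\ .
\]
Letting $n\to\infty$, we see that $W+y^\infty$ solves \eqref{ode}. It lies within $2\eps_N$ of $W+y$, and $W+\mathcal Q$ is dense.
\end{proof}

\begin{remarks}\hspace{1pt}
\begin{enumerate}
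\item This drift is integrable, so by Theorem \ref{legall} the sde has a pathwise unique strong solution. The two kinds of uniqueness therefore differ already for autonomous integrable drifts on the line.
\item The exponent $3/2$ in Theorem \ref{occupation} is optimal too. With a smaller one, the proof of Theorem \ref{main} would apply to this drift.
\item Theorems \ref{main} and \ref{counter} settle the scale $L\log^\gamma L$. They do not decide finer classes, such as the one obtained by dividing the weight $\log^{3/2}$ by an iterated logarithm.
\end{enumerate}
\end{remarks}

\section{Arbitrary initial conditions}\label{sec-unif}

The null set in Theorem \ref{main} depends on $x_0$. We finish by asking when one null set serves for all initial times and points. The proof uses the familiar duality between branching forward in time and coalescing backward; compare \cite{BK} for skew Brownian motion. The use of the maximal function follows \cite{Zh}.

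\begin{theorem}\label{uniform}\hspace{1pt}
\begin{enumerate}[(a)]
\item If $b\in L^2_{\rm loc}$, then almost surely, for all $0\le s<t\le T$ and all $z\in\R$, the equation $dx=b(x)\,dt+dW$ has at most one solution on $[s,t]$ with $x_s=z$.
\item If $1/2<\alpha<1$ and $b(x)=|x|^{-\alpha}\ind_{\{0<|x|\le1\}}$, this fails with positive probability. Hence $L^2_{\rm loc}$ cannot be replaced by $L^p$ for any $p<2$.
\end{enumerate}
\end{theorem}
\begin{proof}
By truncation, assume that $b$ has compact support. Read backward from a fixed time $t$, the equation has drift $-b$ and is driven by the Brownian motion $\widehat W_u=W_{t-u}-W_t$. By Theorem \ref{main}, the backward solution from a fixed point is almost surely unique and adapted to $\widehat W$.

Let $\Phi(x)=\int_0^x\exp(2\int_0^zb)\,dz$. It transforms backward solutions into solutions of $dY=\sigma(Y)\,d\widehat W$. Here $\sigma=\Phi'\circ\Phi^{-1}$ is bounded above and away from zero, and $\sigma'=2b\circ\Phi^{-1}$. For two such solutions $Y\le\widetilde Y$, write $\Delta=\widetilde Y-Y$.

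(a) Suppose that two different forward solutions start from $(s,z)$. Passing to their minimum and maximum, we may assume $x\le\tilde x$. There are rationals $t,q,q'$ with $x_t<q<q'<\tilde x_t$. The maximum of $x$ and the backward solution from $(t,q)$ is again a backward solution from $(t,q)$, so it equals that solution. Arguing likewise for $\tilde x$ and for $q'$, both backward solutions are trapped between $x$ and $\tilde x$. They therefore meet at time $s$.

It remains to show that two backward solutions from fixed distinct points almost surely never meet. Let $f\in L^2(\R)$ be the Hardy--Littlewood maximal function of $\sigma'$. Then $|\sigma(\widetilde Y)-\sigma(Y)|\le C\Delta f(Y)$, and $\int_0^tf(Y_u)^2du<\infty$ by the occupation formula. So $\Delta$ is a positive multiple of a stochastic exponential and does not vanish.

(b) Take $t=T$, $Y_0=0$ and $\widetilde Y_0=\delta\in(0,1)$. If the two paths meet, then, read forward, they give two solutions with the same initial condition. Suppose that for every $\delta$ they almost surely do not meet. Let $\tau$ be the minimum of $T$ and the first time at which $\Delta=1$. Since $\Delta$ is a non-negative martingale, $\Prob(\tau<T)\le\delta$.

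Before $\tau$, whenever $Y\le0\le\widetilde Y$, we have $\sigma(\widetilde Y)-\sigma(Y)\ge c\Delta^{1-\alpha}$. It\^o's formula for $\Delta^{2\alpha-1}$ therefore gives
\[
\E\int_0^\tau\Delta^{-1}\ind_{\{Y\le0\le\widetilde Y\}}\,du\le C\delta^{2\alpha-1}\ .
\]
For $v\in[0,1]$, the martingale $Y^v=Y+v\Delta$ has a bounded diffusion coefficient. Let $\ell^v$ be its local time at $0$ up to time $\tau$. By Fatou's lemma, and because each path of $\Delta$ is bounded away from zero,
\[
\int_0^1\ell^v\,dv\le\liminf_{\eps\to0}\frac C\eps\int_0^\tau\!\!\int_0^1\ind_{\{|Y^v|<\eps\}}\,dv\,du\le C\int_0^\tau\Delta^{-1}\ind_{\{Y\le0\le\widetilde Y\}}\,du\ .
\]
Tanaka's formula now yields
\[
\E Y_\tau^+\le\int_0^1\E(Y^v_\tau)^+\,dv\le\delta+C\delta^{2\alpha-1}\ .
\]
But $\E Y^+_\tau\ge\E[Y_T^+\ind_{\{\tau=T\}}]$, which tends to $\E Y_T^+>0$ as $\delta\to0$. This is a contradiction.
\end{proof}

\end{document}
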